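\documentclass[11pt]{amsart}
\usepackage{times}
\usepackage{amssymb}
\usepackage{eucal}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\newcommand{\lra}{\longrightarrow}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}

\theoremstyle{remark}
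\newtheorem*{Remark}{Remark}
\newtheorem*{Remarks}{Remarks}
\newtheorem*{Definition}{Definition}
\newtheorem*{Example}{Example}

\begin{document}

\title[An indecomposable bundle of rank four on $\PP^6$]{An Indecomposable Vector Bundle of Rank Four on $\PP^6$ and Modules of Constant Jordan Type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} Over an algebraically closed field of characteristic $2$, we construct an indecomposable vector bundle of rank $4$ on $\PP^6$. To our knowledge, this is the first example, in any characteristic, of an indecomposable bundle on a projective space of dimension $n\ge 6$ whose rank lies strictly between $1$ and $n-1$. The bundle is symplectic and has no proper non-zero subbundles. It arises from a general procedure that turns suitable alternating $(N\!\times\!N)$-matrices of constant rank $2$ on $\PP^{n-1}$ into bundles of rank $N-2$ on $\PP^n$. As an application, we obtain a module of constant Jordan type for $(\ZZ/(2))^7$ that has four non-projective Jordan blocks and admits no non-trivial locally split filtration. \end{abstract}

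\maketitle

\section*{Introduction}
Let $E_r$ be an elementary abelian $p$-group of rank $r$, and let $k$ be an algebraically closed field of characteristic $p$. A $kE_r$-module of constant rank determines a morphism from $\PP^{r-1}$ to a Grassmannian. Farnsteiner \cite{Fa} combined this construction with Tango's results on such morphisms to show that modules of constant rank and of small dimension are trivial. The dimension is only one measure of size, another being the number of non-projective Jordan blocks. For modules of constant Jordan type \cite{CFP}, the block multiplicities are the ranks of certain vector bundles on $\PP^{r-1}$, see \cite{FP,BP}. When $p=2$, every vector bundle occurs in this way \cite{BP}. The study of modules with few non-projective blocks thus leads to a classical problem, which is among the motivations of the theory (cf.\ \cite{Be}): {\it are there indecomposable bundles on $\PP^n$ whose rank is small compared with $n$?}

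Indecomposable bundles of rank $n-1$ exist on every $\PP^n$ \cite{Ve,Ta1}. Below that rank, the published examples live on $\PP^4$ and $\PP^5$. They include the Horrocks--Mumford bundle of rank $2$ on $\PP^4$ \cite{HM}, Horrocks' bundles of rank $3$ on $\PP^5$ \cite{Ho}, and Tango's bundle of rank $2$ on $\PP^5$ in characteristic $2$ \cite{Ta2}. Further families on these two spaces were found in positive characteristic by Kumar \cite{Ku} and by Kumar, Peterson and Rao \cite{KPR1}. The problem goes back at least to Hartshorne's articles \cite{Ha1,Ha2}, and the introduction of \cite{RR} gives a recent account. As far as we know, no indecomposable bundle of rank $s$ with $2\le s\le n-2$ has been constructed on any $\PP^n$ with $n\ge 6$, in any characteristic. By \cite{KPR2}, such a bundle cannot be the cohomology of a monad whose terms are sums of line bundles.

Our main result provides an example for $n=6$. We write $h$ for the class of a hyperplane.

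\begin{ThmA} Let $k$ be an algebraically closed field of characteristic $2$. There exists a symplectic vector bundle $\cE$ of rank $4$ on $\PP^6$ with total Chern class
\[ c(\cE)=1+630h^2+180873h^4.\]
The only subbundles of $\cE$ are $(0)$ and $\cE$. In particular, $\cE$ is indecomposable. \end{ThmA}

The construction is explicit. After some preliminaries on bundles of rank $2$, we describe in Section \ref{S:Ext} a way of passing from $\PP^{n-1}$ to $\PP^n$.

\begin{ThmB} Let $k$ be an algebraically closed field of characteristic $2$, and let $n\ge 3$ and $N=2\ell+2\ge 4$. Let $(\eta_{ij})$ be an alternating $(N\!\times\!N)$-matrix over $k[T_1,\ldots,T_n]$ which has rank $2$ at every point of $k^n\smallsetminus\{0\}$. Suppose there are positive integers $d_1,\ldots,d_N,\delta$ such that $\eta_{ij}$ is homogeneous of degree $d_i+d_j$,
\[ d_1+d_2=\cdots=d_{2\ell-1}+d_{2\ell}=2\delta \ \ \ \text{and} \ \ \ 2d_{N-1}=2d_N=\delta.\]
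If $\sum_{i=1}^\ell\eta_{2i-1,2i}$ is a square, then $(\eta_{ij})$ gives rise to a symplectic vector bundle of rank $N-2$ on $\PP^n$, whose Chern classes are given by formula \eqref{E:Chern} below. \end{ThmB}

The matrix defines a bundle $\cS$ of rank $2$ on $\PP^{n-1}$. We pull $\cS$ back to the complement of a point $o\in\PP^n$ and form a monad
\[ \cS(-\delta)\lra \cS\oplus\cS\oplus\cV\lra\cS(\delta),\]
in which $\cV$ is a sum of $N-2$ line bundles. In general $\cS$ does not extend across $o$. However, its four copies cancel near that point, so that the cohomology of the monad does extend. The monad condition amounts to a single quadratic equation, which in characteristic $2$ is solved by extracting a square root. In Section \ref{S:P6} we write down a $(6\!\times\!6)$-matrix in six variables to which Theorem B applies, and we deduce Theorem A. Section \ref{S:App} translates the result into statements about morphisms to Grassmannians and about $kE_7$-modules.

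Several ingredients have predecessors. The use of nilpotent endomorphisms of a bundle on $\PP^{n-1}$ to build bundles on $\PP^n$ is due to Kumar \cite{Ku}. The closest earlier work is \cite{KPR1}, where bundles of small rank on $\PP^4$ and $\PP^5$ are obtained from bundles of rank $2$ with few generators by means of the Frobenius map. Our monad is modelled on that of Atiyah, Drinfeld, Hitchin and Manin \cite{ADHM}, with a vector space replaced by the bundle $\cS$. The matrix of Section \ref{S:P6} comes from the Cayley bundle on the five-dimensional quadric \cite{Ot}, which also underlies Tango's bundle \cite{Fae}. We pull it back with unequal weights, a device that goes back to Horrocks \cite{Ho}. The proofs of Theorems A and B do not depend on results from these papers.

We obtain no examples in characteristic different from $2$, and none on $\PP^n$ for $n\ge 7$. Hartshorne's conjecture on bundles of rank $2$ is not affected.

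\bigskip

\section{Alternating matrices and bundles of rank two}\label{S:Alt}
From now on, $k$ is an algebraically closed field of characteristic $2$. This section fixes our conventions and relates alternating matrices of constant rank $2$ to vector bundles.

\subsection{Conventions}
A {\it subbundle} of a vector bundle is a subsheaf that is locally a direct summand. On a variety, the kernel and the image of a homomorphism of bundles are subbundles whenever the homomorphism has the same rank on all fibres. A bundle $\cG$ is {\it symplectic} if it is equipped with a bilinear form $\cG\times\cG\lra\cO$ that is alternating and non-degenerate on every fibre. In our characteristic, alternating forms are symmetric. A matrix is alternating if it is symmetric with zero diagonal.

For a bundle $\cG$ on a subvariety of a projective space, we use the same symbol for a homomorphism defined on $\cG$ and for all its twists. A homogeneous polynomial of degree $e$ is viewed as a homomorphism $\cG(j)\lra\cG(j+e)$. When working at a point $x$, we choose a vector representing $x$. This identifies the fibres at $x$ of all twists of $\cG$.

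We identify the Chow ring of $\PP^n$ with $\ZZ[h]/(h^{n+1})$. The only properties of Chern classes that we need are their functoriality, the Whitney formula, the formula for twists, and the vanishing $c_i(\cG)=0$ for $i>\rk\cG$, see \cite[\S3.2]{Fu}.

\subsection{Pl\"ucker matrices}
Let $R:=k[T_1,\ldots,T_n]$, where $n\ge 3$, and consider the associated projective space $\PP^{n-1}$. We write $R_e$ for the space of homogeneous polynomials of degree $e$.

\begin{Definition} Let $d_1,\ldots,d_N$ be positive integers. An alternating $(N\!\times\!N)$-matrix $\eta=(\eta_{ij})$ over $R$ is a {\it Pl\"ucker matrix of type $(d_1,\ldots,d_N)$}, provided
\begin{enumerate}
\item[(a)] $\eta_{ij}\in R_{d_i+d_j}$ for all $i,j$, and
\item[(b)] $\eta(x)$ has rank $2$ for every $x\in k^n\smallsetminus\{0\}$.
\end{enumerate} \end{Definition}

\noindent
The entries of $\eta$ are the Pl\"ucker coordinates of a morphism $k^n\smallsetminus\{0\}\lra\Gr_2(k^N)$ to the Grassmannian of planes in $k^N$. If the $d_i$ coincide, this morphism factors through $\PP^{n-1}$. It will be essential for us to allow different $d_i$.

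\begin{Lem}\label{PM1} Let $\eta$ be a Pl\"ucker matrix of type $(d_1,\ldots,d_N)$. Then there are a symplectic bundle $(\cS,\langle\, ,\,\rangle)$ of rank $2$ on $\PP^{n-1}$ and sections $s_i\in\HH^0(\PP^{n-1},\cS(d_i))$ such that
\begin{enumerate}
\item $s_1,\ldots,s_N$ span every fibre of $\cS$, and
\item $\langle s_i,s_j\rangle=\eta_{ij}$ for all $i,j$.
\end{enumerate}
These properties determine $\cS$ up to isomorphism, and $c_1(\cS)=0$. \end{Lem}

\begin{proof} By (a), the matrix $\eta$ defines an alternating form on $\cA:=\bigoplus_{i=1}^N\cO(-d_i)$ with values in $\cO$. By (b), the associated map $\cA\lra\cA^\vee$ has rank $2$ on every fibre, so its kernel $\cK$ is a subbundle. Then $\cS:=\cA/\cK$ is symplectic of rank $2$, and the maps $\cO(-d_i)\lra\cS$ are the required sections.

Any other bundle $\cS'$ with such sections receives a surjection $\cA\lra\cS'$ that respects the forms. Since the form on $\cS'$ is non-degenerate, the kernel of this surjection is $\cK$. Finally, the form trivializes $\bigwedge^2\cS$, so that $c_1(\cS)=0$. \end{proof}

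\noindent
We call $\cS$ the {\it bundle of $\eta$}. The next result collects the linear algebra behind our construction.

\begin{Lem}\label{PM2} Let $\cS$ be a symplectic bundle of rank $2$ on a subvariety $X$ of a projective space, and let $s\in\HH^0(X,\cS(d))$ and $s'\in\HH^0(X,\cS(d'))$. Given a homogeneous polynomial $f$ of degree $2d$, put
\[ A : \cS\lra\cS(2d) \ \ ; \ \ m\mapsto fm+\langle s,m\rangle s.\]
Then the following statements hold:
\begin{enumerate}
\item $\langle s,m\rangle s'+\langle s',m\rangle s=\langle s,s'\rangle m$ for every local section $m$ of $\cS$.
\item $\langle Am,m'\rangle=\langle m,Am'\rangle$ for all local sections $m,m'$, and $A^2=f^2$.
\item If an element $m$ of a fibre of $\cS$ satisfies $Am=0$, then $\langle s,m\rangle=0$.
\end{enumerate} \end{Lem}

\begin{proof} (1) The map $(a,b,c)\mapsto\langle a,b\rangle c+\langle b,c\rangle a+\langle c,a\rangle b$ is trilinear and alternating. As $\bigwedge^3\cS=(0)$, it vanishes.

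(2) Both sides of the first identity equal $f\langle m,m'\rangle+\langle s,m\rangle\langle s,m'\rangle$. Write $A=f+B$, where $Bm:=\langle s,m\rangle s$. Since $\langle s,s\rangle=0$, we have $B^2=0$. Hence $A^2=f^2+2fB+B^2=f^2$.

(3) We may assume that $m\ne 0$. By (2) we have $f^2m=A^2m=0$, so $f$ vanishes at the point in question. Thus $\langle s,m\rangle s=0$. This means that $\langle s,m\rangle=0$ or that $s$ vanishes at that point, and the second alternative implies the first. \end{proof}

\bigskip

\section{From $\PP^{n-1}$ to $\PP^n$}\label{S:Ext}
In this section we prove Theorem B. We first construct a bundle on the complement of a point of $\PP^n$ and then show that it extends.

\subsection{The monad}\label{S:Mon}

\begin{Definition} Let $N=2\ell+2\ge 4$. A Pl\"ucker matrix $\eta$ of type $(d_1,\ldots,d_N)$ is {\it admissible}, provided there are $\delta>0$ and $w\in R_\delta$ such that
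\begin{enumerate}
\item[(A1)] $d_{2i-1}+d_{2i}=2\delta$ for $1\le i\le\ell$,
\item[(A2)] $2d_{N-1}=2d_N=\delta$, and
\item[(A3)] $\sum_{i=1}^\ell\eta_{2i-1,2i}=w^2$.
\end{enumerate} \end{Definition}

\noindent
For the remainder of the section we fix such a matrix. Let $\PP^n$ have homogeneous coordinates $T_0,\ldots,T_n$, and put
\[ o:=(1\!:\!0\!:\cdots:\!0) \ \ \ ; \ \ \ U:=\PP^n\smallsetminus\{o\}.\]
The projection $\pi:U\lra\PP^{n-1}$ from $o$ satisfies $\pi^\ast\cO(1)=\cO_U(1)$, and it identifies the hyperplane $H:=\{T_0=0\}\subseteq U$ with $\PP^{n-1}$. We pull the bundle of $\eta$ and its sections back to $U$, keeping the notation $\cS$ and $s_i$. The $s_i$ still span every fibre of $\cS$.

On all of $\PP^n$ we have the bundle
\[ \cV:=\bigoplus_{i=1}^{2\ell}\cO(d_i-\delta).\]
In view of (A1), it is symplectic with respect to the form
\[ \omega(v,v'):=\sum_{i=1}^\ell(v_{2i-1}v'_{2i}+v_{2i}v'_{2i-1}).\]
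Using (A1) and (A2), we define the following homomorphisms of bundles on $U$:
\begin{align*}
J&:\cS(-\delta)\lra\cV & &; & m&\mapsto(\langle s_1,m\rangle,\ldots,\langle s_{2\ell},m\rangle),\\
I&:\cV\lra\cS(\delta) & &; & v&\mapsto\textstyle\sum_{i=1}^\ell(v_{2i-1}s_{2i}+v_{2i}s_{2i-1}),\\
P&:\cS\lra\cS(\delta) & &; & m&\mapsto T_0^\delta m+\langle s_{N-1},m\rangle s_{N-1},\\
Q&:\cS\lra\cS(\delta) & &; & m&\mapsto (T_0^\delta+w)m+\langle s_N,m\rangle s_N.
\end{align*}
Lemma \ref{PM2}(1),(2) and (A3) yield
\begin{equation}\label{E:Sq} P^2=T_0^{2\delta} \ \ \ ; \ \ \ Q^2=T_0^{2\delta}+w^2 \ \ \ ; \ \ \ IJ=\sum_{i=1}^\ell\langle s_{2i-1},s_{2i}\rangle=w^2. \end{equation}
Let $\cW:=\cS\oplus\cS\oplus\cV|_U$ be the orthogonal direct sum, a symplectic bundle of rank $2\ell+4$ whose form we denote by $(\, ,\,)$. We consider the sequence
\begin{equation}\label{E:Monad} \cS(-\delta)\stackrel{\alpha}{\lra}\cW\stackrel{\beta}{\lra}\cS(\delta), \end{equation}
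where
\[ \alpha(m):=(Pm,Qm,Jm) \ \ \ ; \ \ \ \beta(m_1,m_2,v):=Pm_1+Qm_2+Iv.\]

\begin{Prop}\label{Mo1} The following statements hold:
\begin{enumerate}
\item We have $\beta\circ\alpha=0$.
\item At every point of $U$, the map $\alpha$ is injective and the map $\beta$ is surjective on the fibres.
\item The sheaf $\cE_U:=\ker\beta/\im\alpha$ is a symplectic bundle of rank $N-2$ on $U$.
\end{enumerate} \end{Prop}

\begin{proof} (1) By \eqref{E:Sq}, we have
\[ \beta\circ\alpha=P^2+Q^2+IJ=T_0^{2\delta}+(T_0^{2\delta}+w^2)+w^2=0.\]

(2) Let $m$ be an element of a fibre of $\cS$ with $\alpha(m)=0$. The equation $Jm=0$ says that $\langle s_i,m\rangle=0$ for $1\le i\le 2\ell$. By Lemma \ref{PM2}(3), the equations $Pm=0$ and $Qm=0$ give $\langle s_{N-1},m\rangle=0$ and $\langle s_N,m\rangle=0$. Since $s_1,\ldots,s_N$ span the fibre and the form is non-degenerate, we obtain $m=0$.

The definitions of $I$ and $J$ show that $\langle Iv,m\rangle=\omega(v,Jm)$. Together with Lemma \ref{PM2}(2), this implies
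\begin{equation}\label{E:Adj} \langle\beta(a),m\rangle=(a,\alpha(m)) \end{equation}
for all local sections $a$ of $\cW$ and $m$ of $\cS(-\delta)$. Thus $\beta$ is the adjoint of $\alpha$, and hence it is surjective on every fibre.

(3) By (1) and (2), $\im\alpha\subseteq\ker\beta$ are subbundles of $\cW$ of ranks $2$ and $2\ell+2$. Identity \eqref{E:Adj} shows that $\ker\beta=(\im\alpha)^\perp$. Consequently, $\cE_U$ is locally free of rank $2\ell=N-2$, and $(\, ,\,)$ induces a non-degenerate alternating form on it. \end{proof}

\subsection{Extension across the centre of projection}
We now turn to the point $o$, at which $\cS$ is not defined. The following result is the precise form of Theorem B.

\begin{Thm}\label{Ex1} Let $\eta$ be an admissible Pl\"ucker matrix of type $(d_1,\ldots,d_N)$ on $\PP^{n-1}$, whose bundle has total Chern class $1+\gamma h^2$. Then the following statements hold:
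\begin{enumerate}
\item There exists a symplectic bundle $\cE$ of rank $N-2$ on $\PP^n$ such that $\cE|_U\cong\cE_U$.
\item We have
\begin{equation}\label{E:Chern} c(\cE)\equiv\frac{(1+\gamma h^2)^2\,\prod_{i=1}^\ell\bigl(1-(d_{2i}-\delta)^2h^2\bigr)}{\bigl(1+(\delta^2+\gamma)h^2\bigr)^2-4\delta^2h^2} \pmod{h^n}. \end{equation}
\end{enumerate} \end{Thm}

\begin{proof} (1) Let $D\subseteq\PP^n$ be the open set on which $T_0(T_0^\delta+w)$ does not vanish. The polynomial $w\in R_\delta$ does not involve $T_0$, so it vanishes at $o$. Hence $o\in D$ and $\PP^n=U\cup D$.

By \eqref{E:Sq}, the maps $P$ and $Q$ are isomorphisms over $U\cap D$. Over this set we may therefore define
\[ \tau:\cV\lra\ker\beta \ \ ; \ \ v\mapsto(P^{-1}Iv,0,v).\]
The map $\tau$ is injective, and its image consists of those local sections of $\ker\beta$ whose second component vanishes. The second component of $\alpha$ is the isomorphism $Q$. Thus every local section $(m_1,m_2,v)$ of $\ker\beta$ is congruent modulo $\im\alpha$ to exactly one section with vanishing second component, namely $(m_1,m_2,v)+\alpha(Q^{-1}m_2)$. As a result, $\tau$ induces an isomorphism
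\[ \cV|_{U\cap D}\stackrel{\sim}{\lra}\cE_U|_{U\cap D}.\]
Gluing $\cV|_D$ and $\cE_U$ along this isomorphism, we obtain a vector bundle $\cE$ of rank $N-2$ on $\PP^n$.

It remains to extend the form. Since $P$ is self-adjoint with square $T_0^{2\delta}$, we have
\[ (\tau(v),\tau(v'))=\omega(v,v')+T_0^{-2\delta}\langle Iv,Iv'\rangle.\]
The coefficients of the bilinear form $\langle Iv,Iv'\rangle$ are entries of $\eta$, and these polynomials vanish at $o$. Hence the right-hand side is a regular alternating form on $\cV|_D$, which agrees with $\omega$ on the fibre at $o$. It follows that the form of $\cE_U$ extends to a non-degenerate alternating form on $\cE$.

(2) All kernels and images in \eqref{E:Monad} are subbundles, so $\cE|_H$ is the cohomology of the restriction of \eqref{E:Monad} to $H\cong\PP^{n-1}$. The Whitney formula gives
\[ c(\cE|_H)\,c(\cS(\delta))\,c(\cS(-\delta))=c(\cS)^2\,c(\cV)\]
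in $\ZZ[h]/(h^n)$. Here $c(\cS(\pm\delta))=1\pm2\delta h+(\delta^2+\gamma)h^2$, while (A1) shows that $\cV$ is the sum of the bundles $\cO(d_{2i}-\delta)\oplus\cO(\delta-d_{2i})$. Since $c(\cE|_H)$ is the reduction of $c(\cE)$ modulo $h^n$, formula \eqref{E:Chern} follows. \end{proof}

\begin{Example} Let $n=N=4$, and define an alternating matrix by
\[ \eta_{12}=T_1^8, \ \ \ \eta_{34}=T_2^4, \ \ \ \eta_{13}=T_3^6, \ \ \ \eta_{24}=T_4^6, \ \ \ \eta_{14}=\eta_{23}=T_1^4T_2^2+T_3^3T_4^3.\]
Its Pfaffian $\eta_{12}\eta_{34}+\eta_{13}\eta_{24}+\eta_{14}\eta_{23}$ vanishes, and its entries have no common zero on $\PP^3$. Hence $\eta$ is a Pl\"ucker matrix of type $(4,4,2,2)$. It is admissible, with $\delta=4$ and $w=T_1^4$. Theorem \ref{Ex1} provides a bundle of rank $2$ on $\PP^4$ with Chern class $1+32h^2$, which cannot be a sum of line bundles. Indecomposable bundles of rank $2$ on $\PP^4$ are known from \cite{Ku,KPR1}; the example only illustrates the method. \end{Example}

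\begin{Remark} The characteristic enters through the identity $\beta\circ\alpha=0$. In other characteristics, let $u_1$ and $u_2$ be the scalar parts of $P$ and $Q$, and give the second copy of $\cS$ the opposite form. The image of $\alpha$ is then isotropic if and only if $u_1^2-u_2^2=\pm\sum_{i=1}^\ell\eta_{2i-1,2i}$. If $u_1$ and $u_2$ are monic in $T_0$, this equation forces the right-hand side to be zero. \end{Remark}

\bigskip

\section{A bundle of rank four on $\PP^6$}\label{S:P6}
To obtain a bundle of rank $n-2$ on $\PP^n$ from Theorem \ref{Ex1}, we need an admissible matrix whose size equals the number of variables. In this section we provide one for $n=N=6$.

\subsection{A Pl\"ucker matrix on $\PP^5$}
Let $R=k[T_1,\ldots,T_6]$. We consider the elements
\begin{gather*}
x=(x_1,x_2,x_3):=(T_1^6,T_2^{12},T_3^{12}) \ \ \ ; \ \ \ y=(y_1,y_2,y_3):=(T_4^{14},T_5^8,T_6^8),\\
z:=T_1^3T_4^7+T_2^6T_5^4+T_3^6T_6^4.
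\end{gather*}
Writing $\cdot$ for the standard scalar product on $R^3$, we have
\begin{equation}\label{E:Quad} x\cdot y=z^2. \end{equation}
Put $(b_1,b_2,b_3):=(-4,2,2)$. Then
\begin{equation}\label{E:Deg} \deg x_i=10+b_i \ \ ; \ \ \deg y_i=10-b_i \ \ ; \ \ \deg z=10 \ \ ; \ \ b_1+b_2+b_3=0. \end{equation}
Let $e_1,e_2,e_3$ be the standard basis of $R^3$. For $a\in R^3$ we set $[i,j]_a:=\det(e_i,e_j,a)$. Thus $[i,i]_a=0$, and $[i,j]_a=a_t$ whenever $\{i,j,t\}=\{1,2,3\}$. Since the letter $\delta$ is in use, the Kronecker symbol will be denoted by $\varepsilon_{ij}$.

The rows and columns of our matrix are indexed by the six pairs $ij$ with $i,j\in\{1,2,3\}$ and $i\ne j$. We define
\begin{equation}\label{E:Eta} \eta_{ij,lm}:=x_ix_l\,[j,m]_x+y_jy_m\,[i,l]_y+z\,(\varepsilon_{jl}\,x_iy_m+\varepsilon_{im}\,x_ly_j) \end{equation}
and $d_{ij}:=15+b_i-b_j$. For instance,
\[ \eta_{12,23}=x_1^2x_2+y_2y_3^2+zx_1y_3 \ \ \ ; \ \ \ \eta_{12,21}=x_1x_2x_3+y_1y_2y_3+z(x_1y_1+x_2y_2).\]
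For pairs that share their first or their second index, the definition gives
\begin{equation}\label{E:Cubes} \eta_{ij,im}=x_i^3 \ \ (j\ne m) \ \ \ \ ; \ \ \ \ \eta_{ij,lj}=y_j^3 \ \ (i\ne l). \end{equation}

\begin{Prop}\label{Ma1} Arrange the pairs in the order $21,23,31,32,12,13$. Then the following statements hold:
\begin{enumerate}
\item The matrix $\eta=(\eta_{ij,lm})$ is a Pl\"ucker matrix of type $(21,15,21,15,9,9)$.
\item The matrix $\eta$ is admissible, with $\delta=18$ and $w=T_2^{18}+T_3^{18}$.
\end{enumerate} \end{Prop}

\begin{proof} (1) The right-hand side of \eqref{E:Eta} is symmetric in the pairs $ij$ and $lm$, and it vanishes when they coincide. Hence $\eta$ is alternating. By \eqref{E:Deg}, a non-zero $[j,m]_x$ has degree $10-b_j-b_m$, and a non-zero $[i,l]_y$ has degree $10+b_i+b_l$. It follows that every non-zero summand of \eqref{E:Eta} is homogeneous of degree
\[ 30+b_i-b_j+b_l-b_m=d_{ij}+d_{lm}.\]
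In the given order, the numbers $d_{ij}$ are $21,15,21,15,9,9$.

To determine the rank, we use the cross product on $R^3$. In characteristic $2$ it is commutative and satisfies $(a\times a')\times a''=(a\cdot a'')a'+(a'\cdot a'')a$. This yields
\[ (e_j\times x)\times(e_m\times x)=[j,m]_x\,x \ \ \ ; \ \ \ (e_j\times x)\times e_l=\varepsilon_{jl}\,x+x_le_j.\]
For the vectors
\[ \lambda_{ij}:=x_i\,(e_j\times x)+zy_j\,e_i\in R^3\]
we therefore obtain
\begin{align*}
\lambda_{ij}\times\lambda_{lm}={}&x_ix_l\,[j,m]_x\,x+zx_iy_m\,(\varepsilon_{jl}\,x+x_le_j)\\
&+zx_ly_j\,(\varepsilon_{im}\,x+x_ie_m)+z^2y_jy_m\,(e_i\times e_l).
\end{align*}
We take the scalar product with $y$ and apply \eqref{E:Quad}. The term $zx_ix_ly_jy_m$ occurs twice and cancels, so that
\[ \det(\lambda_{ij},\lambda_{lm},y)=z^2\,\eta_{ij,lm}.\]
At a point of $k^6$ where $z$ does not vanish, $\eta$ is thus the Gram matrix of six vectors for the alternating form $z^{-2}\det(-,-,y)$ on $k^3$. Such a form has rank at most $2$. As these points lie dense in $k^6$, the rank of $\eta$ is at most $2$ everywhere.

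By \eqref{E:Cubes}, a power of each of the variables $T_1,\ldots,T_6$ occurs among the entries of $\eta$. Hence $\eta$ is non-zero at every point of $k^6\smallsetminus\{0\}$. Alternating matrices have even rank, so the rank equals $2$ at all these points.

(2) Conditions (A1) and (A2) read $21+15=2\cdot18$ and $2\cdot9=18$. By \eqref{E:Cubes} we have
\[ \eta_{21,23}+\eta_{31,32}=x_2^3+x_3^3=(T_2^{18}+T_3^{18})^2,\]
which is (A3). \end{proof}

\begin{Remark} Formula \eqref{E:Eta} was obtained from the Cayley bundle on the quadric $x\cdot y=z^2$, using the six sections that correspond to the long roots of $G_2$. The formula makes sense for other weights as well. Conditions (A1) and (A2) dictate the ratio $\deg x_1:\deg x_2:\deg x_3=1:2:2$, and they fail for the equal weights that lead to Tango's bundle \cite{Fae}. \end{Remark}

\begin{Lem}\label{Ma2} The bundle $\cS$ of $\eta$ has total Chern class $1+63h^2$. \end{Lem}

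\begin{proof} Since $\cS$ has rank $2$, it suffices to compute the Chern class of its restriction to the plane $\Pi:=\{T_4=T_5=T_6=0\}$. There we have $y=0$ and $z=0$, so that
\[ \eta_{ij,lm}|_\Pi=x_ix_l\,[j,m]_x.\]
The polynomials $x_1,x_2,x_3$ have no common zero on $\Pi$. Hence there is an exact sequence
\[ (0)\lra\cO_\Pi(-15)\stackrel{x}{\lra}\bigoplus_{j=1}^3\cO_\Pi(b_j-5)\lra\cN\lra(0)\]
with a bundle $\cN$ of rank $2$. The form $\det(-,-,x)$ on the middle term takes values in $\cO_\Pi$ and induces a symplectic structure on $\cN$. Let $\bar e_j\in\HH^0(\Pi,\cN(5-b_j))$ be the section given by the $j$-th summand. The sections $x_i\bar e_j\in\HH^0(\Pi,\cN(d_{ij}))$ with $i\ne j$ have Gram matrix $\eta|_\Pi$. They span every fibre, because the two sections $\bar e_j$ with $j\ne i$ form a basis wherever $x_i\ne0$. The uniqueness assertion of Lemma \ref{PM1} now shows that $\cS|_\Pi\cong\cN$. Consequently,
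\[ c(\cS|_\Pi)=\frac{(1-9h)(1-3h)^2}{1-15h}\equiv 1+63h^2 \pmod{h^3},\]
as asserted. \end{proof}

\subsection{Proof of Theorem A}
Theorem \ref{Ex1} and Proposition \ref{Ma1} provide a symplectic bundle $\cE$ of rank $4$ on $\PP^6$. On the complement of the point $o$, it is the cohomology of the monad
\[ \cS(-18)\lra\cS^{\oplus2}\oplus\cO(3)^{\oplus2}\oplus\cO(-3)^{\oplus2}\lra\cS(18).\]
The following result contains Theorem A.

\begin{Thm}\label{Th1} The following statements hold:
\begin{enumerate}
\item We have $c(\cE)=1+630h^2+180873h^4$.
\item Let $m\ge4$, and let $\varphi:\PP^m\lra\PP^6$ be a non-constant morphism. Then the only subbundles of $\varphi^\ast\cE$ are $(0)$ and $\varphi^\ast\cE$.
\end{enumerate} \end{Thm}

\begin{proof} (1) We apply \eqref{E:Chern} with $\delta=18$, $d_2=d_4=15$ and, by Lemma \ref{Ma2}, $\gamma=63$. The numerator is
\[ \bigl((1+63h^2)(1-9h^2)\bigr)^2=(1+54h^2-567h^4)^2\equiv1+108h^2+1782h^4\pmod{h^6},\]
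and the denominator is
\[ (1+387h^2)^2-1296h^2=1-522h^2+149769h^4.\]
It follows that the odd Chern classes vanish, while
\[ c_2(\cE)=108+522=630 \ \ \ ; \ \ \ c_4(\cE)=1782+522\cdot630-149769=180873.\]
Since $\cE$ has rank $4$, we also have $c_6(\cE)=0$.

(2) We have $630=7\cdot90$ and $180873=3^4\cdot7\cdot11\cdot29$. By Eisenstein's criterion at the prime $7$, the polynomial $X^4+630X^2+180873$ is irreducible over $\QQ$. As $\varphi$ is not constant, $\varphi^\ast\cO(1)\cong\cO(e)$ for some $e>0$. A change of variable shows that
\[ g:=X^4+630e^2X^2+180873e^4\]
is irreducible as well.

Let $\cG\subseteq\varphi^\ast\cE$ be a subbundle of rank $s$, with quotient $\cG'$. The classes $c(\cG)$ and $c(\cG')$ are represented by integer polynomials in $h$ of degrees at most $s$ and $4-s$. Their product has degree at most $4\le m$, so the Whitney formula
\[ c(\cG)\,c(\cG')=1+630e^2h^2+180873e^4h^4\]
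holds in $\ZZ[h]$. Substituting $h=1/X$ and multiplying by $X^4$, we write $g$ as a product of monic integer polynomials of degrees $s$ and $4-s$. Hence $s\in\{0,4\}$. \end{proof}

\begin{Remarks} (1) \ All matrices and maps used above have coefficients in the prime field. Thus $\cE$ is obtained by base change from a bundle over $\mathbb{F}_2$.

(2) \ By Theorem \ref{Th1}(2), the bundle $\cE$ remains indecomposable after restriction to any linear subspace of dimension at least $4$, and after any number of Frobenius pull-backs. \end{Remarks}

\bigskip

\section{Morphisms and modules}\label{S:App}
We conclude by returning to the objects considered in \cite{Fa}.

\subsection{Morphisms to Grassmannians}
If the pull-back of the tautological bundle along a morphism $\varphi:\PP^n\lra\Gr_d(V)$ is a sum of line bundles, then $\varphi(x)=\psi_1(x)\oplus\cdots\oplus\psi_d(x)$ for suitable morphisms $\psi_i:\PP^n\lra\PP(V)$. For $(n,d)=(6,4)$, there are morphisms that cannot be refined in any way.

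\begin{Cor}\label{Ap1} There exists a morphism $\varphi:\PP^6\lra\Gr_4(k^{10})$ such that, for $1\le j\le3$, no morphism $\psi:\PP^6\lra\Gr_j(k^{10})$ satisfies $\psi(x)\subseteq\varphi(x)$ for all $x\in\PP^6$. \end{Cor}

\begin{proof} Choose $t$ such that $\cE^\vee(t)$ is generated by its global sections. In the space of all $10$-tuples of global sections, those that fail to span a given fibre form a closed subset of codimension $10-4+1=7$. Since $7>\dim\PP^6$, a general $10$-tuple spans every fibre. Dualizing, we realize $\cE(-t)$ as a subbundle of $\cO^{\oplus10}$, and this defines $\varphi$. A morphism $\psi$ as above would yield a subbundle of rank $j$ of $\cE(-t)$, contrary to Theorem \ref{Th1}. \end{proof}

\subsection{Modules of constant Jordan type}
We write $kE_r=k[X_1,\ldots,X_r]/(X_1^2,\ldots,X_r^2)$. A finite-dimensional $kE_r$-module $M$ has {\it constant rank} $\rk(M)$ if every non-zero linear combination of the $X_i$ acts on $M$ with this rank. Since $p=2$, this is the same as having constant Jordan type
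\[ a(M)[1]\oplus\rk(M)[2], \ \ \ \text{where} \ a(M):=\dim_kM-2\rk(M).\]
A short exact sequence of such modules is {\it locally split} if it splits over the subalgebra generated by any non-zero linear combination of the $X_i$.

Let $Y_1,\ldots,Y_r$ be the coordinates of $\PP^{r-1}$. The operator $\theta:=\sum_{i=1}^rX_i\otimes Y_i$ has square zero. If $M$ has constant rank, the cohomology $\cF_1(M)$ of the complex
\[ M\otimes_k\cO(-1)\stackrel{\theta}{\lra}M\otimes_k\cO\stackrel{\theta}{\lra}M\otimes_k\cO(1)\]
is a vector bundle of rank $a(M)$ on $\PP^{r-1}$. We shall use the following facts, the first two of which are due to Benson and Pevtsova \cite[Thm.~1.1 and \S3]{BP}:
\begin{enumerate}
\item[(F1)] Every vector bundle on $\PP^{r-1}$ is isomorphic to $\cF_1(M)$ for some $kE_r$-module $M$ of constant rank.
\item[(F2)] The functor $\cF_1$ sends locally split exact sequences of modules of constant rank to exact sequences.
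\item[(F3)] A module $M$ of constant rank is projective if and only if $a(M)=0$ (Dade's lemma \cite{Da}).
\end{enumerate}
Farnsteiner's {\it degree} $\deg(M)$ is the degree of the morphism that sends a point of $\PP^{r-1}$ to the image of the corresponding operator on $M$, composed with the Pl\"ucker embedding \cite{Fa}. Equivalently, the subbundle $\im\theta\subseteq M\otimes_k\cO$ has first Chern class $-\deg(M)$.

\begin{Cor}\label{Ap2} There exists an indecomposable $kE_7$-module $M$ of constant rank for which the following statements hold:
\begin{enumerate}
\item We have $\cF_1(M)\cong\cE$. In particular, $a(M)=4$.
\item If $(0)\lra M'\lra M\lra M''\lra(0)$ is a locally split exact sequence of modules of constant rank, then $M'=(0)$ or $M''=(0)$.
\item We have $2\deg(M)=\rk(M)$.
\end{enumerate} \end{Cor}

\begin{proof} The rank of an operator is lower semicontinuous, so direct summands of modules of constant rank again have constant rank. By (F1) there is a module $M$ of constant rank with $\cF_1(M)\cong\cE$. As $\cF_1$ is additive and vanishes on projective modules, we may assume that $M$ has no non-zero projective summand. This gives (1).

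Consider a sequence as in (2). By (F2), $\cF_1(M')$ is a subbundle of $\cE$ with quotient $\cF_1(M'')$. Theorem \ref{Th1} forces $a(M')=0$ or $a(M'')=0$, so that one of the two modules is projective by (F3). Since $kE_7$ is self-injective, that module is a direct summand of $M$, and hence it is zero. This proves (2). Applying (2) to split sequences, we see that $M$ is indecomposable.

Finally, the exact sequence $(0)\lra\ker\theta\lra M\otimes_k\cO\lra(\im\theta)(1)\lra(0)$ gives $c_1(\ker\theta)=\deg(M)-\rk(M)$. Therefore
\[ 0=c_1(\cE)=c_1(\ker\theta)-c_1(\im\theta)=2\deg(M)-\rk(M),\]
which is (3). \end{proof}

\begin{Remark} Modules of constant rank with $a(M)=1$ are endotrivial, see \cite{CFP}. Corollary \ref{Ap2} shows that, in rank $7$, a module with only four non-projective blocks need not be assembled from endotrivial modules by locally split extensions. \end{Remark}

\bigskip

\end{document}
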